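# Explicit restricted isometries of almost linear order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ we construct, in deterministic polynomial time, real $m\times N$ matrices with $m/N\to0$ whose restricted isometry constant of order $m^{1-\varepsilon}$ tends to zero. The best previous exponent was $2/3$, and the exponent $1$ is optimal. The matrices can also be taken to be full spark.

## 1. Introduction

The restricted isometry constant $\delta_k(\Phi)$ of an $m\times N$ matrix is the least $\delta$ such that
$$(1-\delta)\|x\|_2^2\le\|\Phi x\|_2^2\le(1+\delta)\|x\|_2^2$$
for all $x$ with at most $k$ nonzero entries [CT]. If $\delta_{2k}<\sqrt2-1$, then $\ell_1$ minimization stably recovers every $k$-sparse vector [Can]. Random matrices achieve this with $k$ of order $m/\log(eN/m)$.

Tao [Tao] asked for a deterministic construction. Alexeev, Cahill and Mixon [ACM] constructed *full spark* frames, in which any $m$ columns are independent, and proposed them as a step toward this goal. Following [KM], we measure progress by the largest $\alpha$ for which a deterministic polynomial-time algorithm produces a family with
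$$m/N\to0,\qquad \delta_k\to0,\qquad k=m^{\alpha-o(1)}.$$

| Exponent $\alpha$ | Source |
|---|---|
| $1/2$ | coherence bounds, e.g. DeVore [DeV] |
| $1/2+\varepsilon_0$, for a small $\varepsilon_0>0$ | Bourgain, Dilworth, Ford, Konyagin, Kutzarova [BDFKK] |
| $1/2+8.15\cdot10^{-8}$ | Ford, Kutzarova, Shakan [FKS] |
| $2/3$ | Kümmerle, Mixon [KM] |

Kümmerle and Mixon also showed that no argument using only the absolute values of the Gram matrix can pass $2/3$. We obtain $\alpha=1$. Logarithms are in base 2 throughout.

**Theorem 1.** *There is an absolute constant $C$ with the following property. For every $\varepsilon>0$ there are $\gamma>0$, $N_0$, and a deterministic algorithm which, given integers $N\ge N_0$ and*
$$N\,2^{-(\log N)^\gamma}\le m\le N,$$
*outputs in time $N^C$ a rational full spark $m\times N$ matrix $\Phi$ with*
$$\delta_k(\Phi)\le 2^{-(\log N)^\gamma}\qquad\text{for }k=\lfloor N^{1-\varepsilon}\rfloor .$$

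**Corollary 2.** *There is a polynomial-time constructible family of real full spark matrices with $m/N\to0$, $\delta_k\to0$ and $k=m^{1-o(1)}$.*

The exponent is optimal, since $\delta_k<1$ forces $k\le m$. The ratio $N/m$ in Theorem 1 can exceed every power of $\log N$, but it is $N^{o(1)}$. We do not treat polynomial ratios, which [BDFKK] and [KM] allow at smaller sparsity. The threshold $N_0$ is far too large for practical use.

### Outline

We construct functions $H_i$ on $\mathbb F_2^n$ such that $H_iH_{i'}$, for $i\ne i'$, is almost orthogonal to $x^2$ whenever $x$ has sparse Fourier transform. Each $H_i$ is a normalized signed sum of $D$ functions $f_\pi$. For every sparse set $T$ of frequencies, these have two properties.

* **Spreading.** For any function $v$ and most $\pi$, the product $f_\pi v$ has little Fourier mass on $T$.
* **Cancellation.** Each frequency in $T$ is exceptional for at most $n$ indices. If $x$ avoids the frequencies exceptional for $\pi$ or $\pi'$, then $\langle x,f_\pi f_{\pi'}x\rangle$ is much smaller than $\|x\|^2/D$.

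Spreading handles the exceptional frequencies, and cancellation handles the rest.

The two requirements appear to conflict. Spreading needs a very broad spectrum. Cancellation comes from small-bias distributions, which usually control only functions of small Fourier $\ell_1$ norm. Lemma 4 resolves this. It gives a Boolean function whose spectrum is broad in the $L^2$ sense, but which is sandwiched in $L^1$ between functions of very small Fourier $\ell_1$ norm. An induction then raises the sparsity exponent by a fixed amount at each step.

Several ideas come from earlier work. Sandwiching is a standard tool in pseudorandomness [Baz], and its relation to $L^2$ approximation was raised in [BGP]. Increasing spread by combining an uncertainty principle with extractors is due to Indyk [Ind]. Lemma 7 uses the polynomial proof of the joints theorem [KSS, Qui]. Section 5 adapts alternating extraction [DP] and correlation breakers with advice [Coh, CGL, CL] to Fourier-sparse functions. Apart from textbook facts, we quote only two theorems, both from [GUV].

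## 2. Notation and envelopes

For real functions on $\mathbb F_2^n$, put $\langle f,g\rangle=\mathbb E fg$ and $\|f\|^2=\mathbb Ef^2$. Write
$$\chi_u(\xi)=(-1)^{u\cdot\xi},\qquad \hat f(u)=\langle f,\chi_u\rangle,\qquad \|f\|_A=\sum_u|\hat f(u)|,\qquad f^a(\xi)=f(\xi+a).$$
The *spectrum* of $f$ is the support of $\hat f$. The orthogonal projection onto functions with spectrum in $S$ is $P_S$. It commutes with translations. A function also denotes the operator of multiplication by it. A random vector $\zeta$ is *$\beta$-biased* if $|\mathbb E\chi_u(\zeta)|\le\beta$ for all $u\neq0$.

We always take $n$ large in terms of the fixed parameters. An object on $\mathbb F_2^n$ is *computable* if it can be tabulated deterministically in time $2^{O(n)}$, with an absolute implied constant.

A **$(W,\delta)$-envelope** for $f$ is a pair of real functions $(p,q)$ with
$$|f-p|\le q\ \text{ pointwise},\qquad \mathbb Ep=0,\qquad \mathbb Eq\le\delta,\qquad \|p\|_A,\|q\|_A\le W.$$

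**Lemma 3.** *Suppose $f,f_1,\dots,f_k$ are bounded by $1$ in absolute value and have $(W,\delta)$-envelopes. Let $\beta\le1$.*

1. *If $\zeta$ is $\beta$-biased, then $|\mathbb Ef(\zeta)|\le\delta+2\beta W$.*
2. *The product $f_1\otimes\dots\otimes f_k$ on disjoint variables has a $((1+W)^k,(1+\delta)^k-1)$-envelope.*
3. *Suppose a map $\Psi$ satisfies $\|\chi_u\circ\Psi\|_A\le W'$ for all $u$, and $|\mathbb E\chi_u\circ\Psi|\le\beta$ for $u\ne0$. Then $f\circ\Psi$ has a $(2WW',\delta+2\beta W)$-envelope.*

*Proof.* For (1), expand $p$ and $q$ in characters. For (2), use $\prod p_i$ and $\prod(1+q_i)-1$. For (3), use $p\circ\Psi-\mu$ and $q\circ\Psi+|\mu|$, where $\mu=\mathbb E\,p\circ\Psi$ satisfies $|\mu|\le\beta W$. ∎

## 3. A broad spectrum with a small envelope

It is essential that the exponent $1/20$ below does not depend on $c$.

**Lemma 4.** *For every $c\in(0,1)$ there is $\gamma>0$ such that, for all large $\ell$, there is a computable $g:\mathbb F_2^\ell\to\{\pm1\}$ with a $(2^{c\ell},2^{-\ell^\gamma})$-envelope and a decomposition*
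$$g=g'+g'',\qquad \max_u|\widehat{g'}(u)|\le2^{-\ell/20},\qquad \|g''\|\le2^{-\ell^\gamma}.$$

*Proof.* Write $|u|$ for Hamming weight. The degree of a function is the largest weight in its spectrum.

**Step 1: a small gap.** For large $M\equiv3\pmod 4$, define
$$b_M(x)=\sqrt2\,\operatorname{Re}\big(e^{-\mathrm i\pi/4}\,\mathrm i^{|x|}\big)\in\{\pm1\},\qquad x\in\mathbb F_2^M.$$
Put $z_k=(-1)^{x_k}$. Since $\mathrm i^{x_k}=(e^{\mathrm i\pi/4}+e^{-\mathrm i\pi/4}z_k)/\sqrt2$, we have
$$\widehat{b_M}(u)=2^{(1-M)/2}\cos\frac{\pi(M-1-2|u|)}4 .\tag{1}$$
This is $\pm2^{(1-M)/2}$ for odd $|u|$ and zero for even $|u|$. Thus $b_M$ has mean zero, and its Fourier mass lies near degree $M/2$. We show that it nevertheless has an envelope of degree at most $2M/5$.

Let
$$U_k=\cos(\pi/8)-\mathrm i\sin(\pi/8)z_k,\qquad U=\prod_{k\le M}U_k.$$
Then $|U_k|=1$ and $\mathrm i^{|x|}=e^{\mathrm i\pi M/4}U^2$. Put $r=\lfloor M/5\rfloor$. Let $V$ be the part of $U$ of degree at most $r$, and let $V_k$ be the homogeneous part of degree $r$ of $\prod_{l<k}U_l$. Grouping monomials by their $(r+1)$-st variable gives
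$$U-V=-\mathrm i\sin(\pi/8)\sum_k V_k\,z_k\prod_{l>k}U_l .$$
Hence $|U-V|^2\le B:=M\sum_k|V_k|^2$, and $B$ has degree at most $2r$. Since $\sin^2(\pi/8)<0.147$, Parseval's identity and Hoeffding's inequality give
$$\mathbb E|V_k|^2\le\Pr\big[\mathrm{Bin}(M,\sin^2(\pi/8))\ge r\big]\le e^{-M/200}.$$
With $\eta=e^{-M/400}$,
$$|U^2-V^2|\le2|U-V|+|U-V|^2\le\eta+2B/\eta ,$$
and the right side has mean at most $(1+2M^2)\eta$. Multiply by $\sqrt2e^{\mathrm i\pi(M-1)/4}$ and take real parts. Then subtract the mean of the approximant and add its absolute value to the majorant. This gives an envelope $(p,q)$ for $b_M$ of degree at most $2M/5$, with $\mathbb Eq\le2^{-M/400}$.

**Step 2: composition.** Fix $j$ with $(2+2j)(8/9)^j\le c$. Put $M_i=1001^{\,j-i}M$ for $1\le i\le j$. Define $F_1=b_{M_1}$, and let $F_i$ be $b_{M_i}$ applied to $M_i$ copies of $F_{i-1}$ on disjoint variables. Each $F_i$ has mean zero. The function $F=F_j$ has $\nu=\prod_iM_i$ variables. Set
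$$t=0.4^j\nu,\qquad h=0.45^j\nu .$$

We claim that $F_i$ has an envelope of degree at most $\prod_{l\le i}(0.4M_l)$ and error at most $2^{-M_i/500}$. Step 1 covers $i=1$. For $i>1$, let $(p,q)$ be the envelope of $b_{M_i}$. For $u\neq0$, let $(p_u,q_u)$ be the envelope from the proof of Lemma 3(2) for the product of the copies of $F_{i-1}$ indexed by $u$. Put $(p_0,q_0)=(1,0)$. Then
$$\sum_u\hat p(u)p_u,\qquad \sum_u\hat q(u)p_u+\sum_u\big(|\hat p(u)|+|\hat q(u)|\big)q_u$$
form an envelope for $F_i$ of the required degree. We have $|\hat p|\le2$ and $|\hat q|\le1$, and the preceding error is at most $2^{-2M_i}$. So the new error is at most
$$2^{-M_i/400}+3\cdot2^{M_i}\big((1+2^{-2M_i})^{M_i}-1\big)\le2^{-M_i/500}.$$
In particular, $F$ has an envelope of degree at most $t$.

By (1), the probability distribution $\hat F^2$ has the following description on the composition tree. The root is selected, and each selected gate selects a uniformly random odd subset of its children. The coefficient is the product of the coefficients at the selected gates.

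Except with probability $2\nu e^{-M/200}$, every selected gate selects at least a $0.45$ fraction of its children. In that case at least $\prod_{i\ge2}(0.45M_i)$ bottom gates are selected, and each contributes a factor of modulus at most $2^{-0.45M_1}$. The coefficient then has modulus at most $2^{-h}$.

Write $F=F'+F''$, where $F''$ contains the coefficients of modulus greater than $2^{-h}$. Then
$$\sum_u\widehat{F'}(u)^4\le2^{-2h},\qquad \|F''\|^2\le2\nu e^{-M/200},\qquad \|F''\|_\infty\le2^h .$$

**Step 3: reducing the dimension.** Let $\ell_0=\lceil8h\rceil$, and let $R:\mathbb F_2^{\ell_0}\to\mathbb F_2^\nu$ be a uniformly random linear map. Recall that
$$\sum_u\hat f(u)^4=\mathbb E\,f(x)f(y)f(z)f(x+y+z).$$
Three random vectors of $\mathbb F_2^{\ell_0}$ are linearly independent except with probability at most $7\cdot2^{-\ell_0}$. When they are, their images are independent and uniform. Therefore
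$$\mathbb E_R\sum_u\widehat{F'\circ R}(u)^4\le2^{-2h}+7\cdot2^{-8h}(1+2^h)^4\le2^{1-2h}.$$
Similarly,
$$\mathbb E_R\|F''\circ R\|^2\le\|F''\|^2+2^{-6h}\le e^{-M/300}.$$
The number of vectors of weight at most $t$ is at most
$$(e\nu/t)^t\le2^{(2+2j)t}\le2^{ch}.$$
So the probability that $R^T$ kills a nonzero one is at most $2^{-7h}$.

By Markov's inequality, some $R$ kills none of these vectors and exceeds neither expectation bound by more than a factor of four. For this $R$, the function $g_0=F\circ R$ has a $(2^{ch+1},2^{-M/500})$-envelope. A coefficient of $g_0$ of modulus greater than $2^{2-h/2}$ is at most twice the corresponding coefficient of $F''\circ R$ in modulus. Hence the coefficients of $g_0$ of modulus greater than $2^{-\ell_0/17}$ have total squared mass at most $16e^{-M/300}$.

**Step 4: computation.** Given $\ell$, choose $M\equiv3\pmod4$ within $4$ of $\ell^{1/(3j)}$. Then $\nu,\ell_0=O_j(\ell^{1/3})$, so exhaustive search finds $R$ in time $2^{o(\ell)}$.

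Let $g$ be the product of $k=\lfloor\ell/\ell_0\rfloor$ copies of $g_0$ on disjoint variables. Outside a set of squared Fourier mass at most $16ke^{-M/300}$, its coefficients have modulus at most $2^{-k\ell_0/17}\le2^{-\ell/20}$. Lemma 3(2) supplies the envelope. Both errors are at most $2^{-\ell^\gamma}$ for $\gamma=1/(4j)$. ∎

## 4. Light sets

From now on, fix a rational $\varepsilon\in(0,1/2)$ and put
$$\theta=\varepsilon/64,\qquad \ell=\lfloor\varepsilon n/8\rfloor .$$
Call an integer $s$ *admissible* if $\log^2n\le s\le\sqrt n$.

Let $A:\mathbb F_2^j\to\mathbb F_2^n$ be linear. A set $X$ is **$t$-light for $A$** if, for every $u\in\mathbb F_2^n$, at most $t$ vectors $v$ satisfy $u+Av\in X$. In that case $X+V$ is $t|V|$-light for every subspace $V$. If the spectrum of $x$ is $t$-light for $A$, then for every $u_0$,
$$\sum_v|\langle x,\chi_{u_0+Av}\,x\rangle|\le\sum_{u,v}|\hat x(u)\hat x(u+u_0+Av)|\le t\|x\|^2.\tag{2}$$
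The last step applies $2|ab|\le a^2+b^2$ to the nonzero terms.

We use two results of Guruswami, Umans and Vadhan [GUV].

**Expander theorem.** *Let $E$ be irreducible of degree $d$ over $\mathbb F_q$, and let $h,r$ be positive integers. Join each polynomial $f$ of degree less than $d$ to the $q$ tuples*
$$\big(w,\ f(w),\ (f^h\bmod E)(w),\ \dots,\ (f^{h^{r-1}}\bmod E)(w)\big),\qquad w\in\mathbb F_q .$$
*Every set $X$ of at most $h^r$ polynomials has at least $(q-(d-1)(h-1)r)|X|$ neighbours.*

**Extractor theorem.** *For $s\ge2\lambda$ there is a polynomial-time map $\mathrm{Ext}:\mathbb F_2^s\times[I]\to\mathbb F_2^\lambda$, with $I\le s^{O(1)}$, with the following property. If $\sigma$ is uniform on a set of size at least $2^{2\lambda}$, and $i$ is independent and uniform, then $\mathrm{Ext}(\sigma,i)$ is within total variation distance $1/4$ of uniform.*

The next lemma is the standard linear form of the expander theorem; see also [Che].

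**Lemma 5.** *For admissible $s$ and an integer $1\le k\le n$, there are computable linear maps $C_w:\mathbb F_2^n\to\mathbb F_2^{k'}$, indexed by $w\in\mathbb F_2^s$, with $k'\le(1+\varepsilon/16)k+s$, such that every nonempty $X$ with $|X|\le2^k$ satisfies*
$$\Pr_{u\in X,\;w}\big[C_wu=C_wu'\text{ for some }u'\in X\setminus\{u\}\big]\le2^{-\theta s}.$$

*Proof.* Take $q=2^s$, $d=\lceil n/s\rceil$, $h=2^{\lfloor(1-2\theta)s\rfloor}$ and $r=\lceil k/\log h\rceil$. Embed $\mathbb F_2^n$ linearly among the polynomials, and let $C_w$ give the last $r$ entries of the tuple. It is $\mathbb F_2$-linear because $h$ is a power of two. Its output length is $rs\le(1+4\theta)k+s$. For each $w$, at most $2(|X|-|C_wX|)$ points take part in collisions. So the probability is at most $2dhr/q\le2n^22^{-2\theta s}\le2^{-\theta s}$. ∎

**Lemma 6.** *For admissible $s$ there are computable injective linear maps $A_w:\mathbb F_2^\ell\to\mathbb F_2^n$, indexed by $w\in\mathbb F_2^s$, with the following property. Suppose $X$ is invariant under translation by a subspace $U$, and $|X|\le2^{(1-\varepsilon/4)n}$. Then there are $U$-invariant sets $X_w\subseteq X$ such that $X_w$ is $1$-light for $A_w$, and each $u\in X$ lies outside $X_w$ for at most a $2^{-\theta s}$ fraction of the $w$.*

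*Proof.* Use Lemma 5 with $k=\lceil(1-\varepsilon/4)n\rceil$. The kernel of $C_w$ has dimension at least $\ell$. Let $A_w$ inject into it.

In a $U$-invariant set, whether a point has a collision under $C_w$ depends only on its $U$-coset. So every nonempty $U$-invariant subset of $X$ has a coset with collisions for at most a $2^{-\theta s}$ fraction of the $w$. Remove such cosets one at a time. Put a coset in $X_w$ if it had no collision under $C_w$ just before its removal. Then $C_w$ is injective on $X_w$, so $X_w$ is $1$-light for $A_w$. ∎

The next lemma gives much weaker lightness, but with very few exceptions for each point.

**Lemma 7.** *For admissible $s$ there are $2^s$ computable linear maps $B_\pi:\mathbb F_2^s\to\mathbb F_2^n$ with the following property. Every $S$ with $|S|\le2^{(1-\varepsilon)n}$ has subsets $S_\pi$ such that $S_\pi$ is $2^{(1-\varepsilon/2)s}$-light for $B_\pi$, and each $u\in S$ lies outside at most $n$ of the $S_\pi$.*

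*Proof.* Put $q=2^s$, $d=\lfloor n/s\rfloor$ and $t=\lfloor q^{1-\varepsilon/2}\rfloor$. Embed $\mathbb F_q^d$ in $\mathbb F_2^n$, and set
$$B_\pi v=v(1,\pi,\dots,\pi^{d-1}),\qquad \pi,v\in\mathbb F_q.$$
Any $d$ of these Vandermonde directions are independent. By treating cosets separately, we may assume $S\subseteq\mathbb F_q^d$.

We claim that each nonempty $X\subseteq S$ has a point for which fewer than $d$ of the lines through it in these directions contain more than $t$ points of $X$. Suppose not. Since
$$\binom{t+d}d\ge(t/d)^d>|X|,$$
a nonzero polynomial of degree at most $t$ vanishes on $X$. Take one of least degree. Its restriction to any line containing more than $t$ points of $X$ is the zero polynomial. So its gradient vanishes on $X$. By minimality, all its partial derivatives are zero polynomials. It is therefore a square, and its square root contradicts minimality.

Remove points with the claimed property one at a time. Put $u$ in $S_\pi$ if its line in direction $\pi$ contained at most $t$ remaining points just before its removal. Considering the first point of $S_\pi$ removed from a given line shows that $S_\pi$ is $t$-light. ∎

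**Lemma 8.** *Suppose the spectrum of $x$ is $t$-light for $A:\mathbb F_2^j\to\mathbb F_2^n$. Let $U\supseteq\operatorname{im}A$ be a subspace. Let $X_w$, for $w\in\mathbb F_2^j$, be $U$-invariant sets such that each point of the spectrum lies outside at most an $\eta$ fraction of them. Writing $1_w$ for the indicator of $\{\xi:A^T\xi=w\}$, we have*
$$\sum_w\|1_wx-P_{X_w}(1_wx)\|^2\le t\eta\|x\|^2 .$$

*Proof.* For a coset $O$ of $U$, put $x_O=P_Ox$. Since $1_w=2^{-j}\sum_v(-1)^{v\cdot w}\chi_{Av}$, the function $1_wx_O$ has spectrum in $O$. By (2), $\|1_wx_O\|^2\le t2^{-j}\|x_O\|^2$. Sum this over the pairs $(O,w)$ with $O\not\subseteq X_w$. ∎

## 5. Selectors

A *cell* is an affine subspace $Z\subseteq\mathbb F_2^n$. Let $V(Z)$ be the space of $u$ for which $\chi_u$ is constant on $Z$. The indicator $1_Z$ has spectrum $V(Z)$, and $\|1_Z\|_A=1$. Multiplication by $1_Z$ commutes with $P_X$ whenever $X$ is $V(Z)$-invariant.

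We now combine the few exceptions of Lemma 7 with the strong lightness of Lemma 6, for two indices at once. To do so, we let the linear maps vary from cell to cell.

**Proposition 9.** *There is $\gamma_0>0$ such that the following holds for integers $\log^2n\le\lambda\le n^{\gamma_0}$ and $1\le L\le\ell$. For each $\pi\in[2^\lambda]$ one can compute*

* *a partition $\mathcal Z_\pi$ of $\mathbb F_2^n$ into cells of codimension at most $\sqrt n$, and*
* *for each $Z\in\mathcal Z_\pi$, a linear map $\Lambda_{\pi,Z}:\mathbb F_2^L\to\mathbb F_2^n$ that is injective modulo $V(Z)$.*

*Every $S$ with $|S|\le2^{(1-\varepsilon)n}$ has subsets $S_\pi$, with each point of $S$ outside at most $n$ of them, satisfying the following.*

*Let $\pi\ne\pi'$, let $a,a'\in\mathbb F_2^n$, and let $V_0$ be a subspace of dimension at most $2\ell$. If $x$ has spectrum in $S_\pi\cap S_{\pi'}$, then there is $\tilde x$ with*
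$$\|\tilde x\|\le\|x\|,\qquad\|x-\tilde x\|\le2^{-\lambda}\|x\|$$
*such that, on every cell*
$$Z^*=(Z+a)\cap(Z'+a')\cap Z_0\qquad(Z\in\mathcal Z_\pi,\ Z'\in\mathcal Z_{\pi'},\ Z_0\text{ a coset of }V_0^\perp),$$
*the spectrum of $1_{Z^*}\tilde x$ is $1$-light for $(v,v')\mapsto\Lambda_{\pi,Z}v+\Lambda_{\pi',Z'}v'$.*

*Proof.* **Construction.** Put $s_0=\lceil12\lambda/\varepsilon\rceil$. Take $2^\lambda$ of the maps $B_\pi$, and the sets $S_\pi$, from Lemma 7 with length $s_0$. Take $\mathrm{Ext}:\mathbb F_2^{s_0}\times[I]\to\mathbb F_2^\lambda$ from the extractor theorem. Set
$$r=\lambda^2,\qquad s=r+\lceil4Ir/\theta\rceil,\qquad t=2^{2Ir},\qquad J=2(\lambda+\lceil\log I\rceil).$$
Then $t^22^{-\theta s}\le2^{-\theta r}$. Choose $\gamma_0$ so that $s_0+I(J+1)(r+s)\le\sqrt n$. In particular, $\lambda,s_0,r,s$ are admissible.

For a word $w$ of admissible length, let $A_w^{(j)}$ be the map of Lemma 6 restricted to its first $j$ coordinates. On input $\xi$, the *query* $\mathsf Q_j(w)$ has answer $(A_w^{(j)})^T\xi$. Call it *short* if $j=r$ and *long* if $j=s$.

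Procedure $\pi$ first reads $\sigma=B_\pi^T\xi$. It then runs $I$ branches. Branch $(\pi,i)$ has a label in $\{0,1\}^J$, consisting of the binary name of $(\pi,i)$ followed by its complement. The branch computes $y_0=\mathsf Q_s(\mathrm{Ext}(\sigma,i))$, and then, for $1\le j\le J$,
$$y_j=\begin{cases}\mathsf Q_s(y_{j-1})&\text{if bit $j$ of its label is }0,\\ \mathsf Q_s(\mathsf Q_r(y_{j-1}))&\text{if bit $j$ of its label is }1.\end{cases}$$
Let $R_\pi$ be the sum of the $I$ final words $y_J$.

The inputs giving a fixed list of answers form a cell, and these cells make up $\mathcal Z_\pi$. On a cell $Z$, put $\Lambda_{\pi,Z}=A_{R_\pi}^{(L)}$ if this map is injective modulo $V(Z)$. Otherwise choose any map that is.

**Reduction to one estimate.** Run procedure $\pi$ on $\xi+a$ and procedure $\pi'$ on $\xi+a'$. The shifts add to each answer a constant determined by the query. This only relabels the answers in Lemma 8.

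Every subspace $U$ used below has dimension at most $3\ell+2\sqrt n$, so Lemma 6 applies to $S+U$. Fix the resulting sets $X_w(U)$ once and for all.

Both $R_\pi$ and $R_{\pi'}$ are constant on a cell $Z^*$. Define
$$X(Z^*)=X_{R_\pi}\big(V(Z^*)+\operatorname{im}A^{(L)}_{R_{\pi'}}\big),\qquad \Pi=\sum_{Z^*}P_{X(Z^*)}1_{Z^*}.$$
Define $X'(Z^*)$ and $\Pi'$ by exchanging $\pi$ and $\pi'$. Then $\Pi$ and $\Pi'$ are commuting orthogonal projections. We will prove
$$\|x-\Pi x\|\le2^{1-2\lambda}\|x\|.\tag{3}$$
The same bound holds for $\Pi'$ by symmetry, so $\tilde x=\Pi\Pi'x$ is close enough to $x$.

Each of $X(Z^*)$ and $X'(Z^*)$ is $1$-light for one of the maps $A^{(L)}_{R_\pi},A^{(L)}_{R_{\pi'}}$ and invariant under the image of the other. Their intersection is therefore $1$-light for the two maps jointly. If either map was replaced in the construction, this intersection is empty, because it is $V(Z^*)$-invariant. So (3) implies the proposition.

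**Finding a good branch.** Assume $\|x\|=1$. Let $U_0=V_0+\operatorname{im}B_\pi+\operatorname{im}B_{\pi'}$. A given $u\in S$ lies outside $X_w(U_0)$ for at most half of the $w\in\mathbb F_2^\lambda$. By the extractor theorem, it lies outside
$$\bigcup_{i\in[I]}X_{\mathrm{Ext}(\sigma,i)}(U_0)\tag{4}$$
for fewer than $2^{2\lambda}$ values of $\sigma$.

Split $x$ according to $\sigma$, and project each part onto the frequencies (4). By Lemma 8, the squared norm lost is at most
$$2^{(1-\varepsilon/2)s_0}\,2^{2\lambda-s_0}\le2^{-4\lambda}.$$
On each coset of $U_0^\perp$, assign each remaining frequency to the first $i$ whose set in (4) contains it. This assignment is $U_0$-invariant. We obtain orthogonal functions $x_1,\dots,x_I$ with
$$\Big\|x-\sum_ix_i\Big\|\le2^{-2\lambda},\qquad\sum_i\|x_i\|^2\le1.$$
On each coset of $U_0^\perp$, the spectrum of $x_i$ is $1$-light for the first query of branch $(\pi,i)$. Here and below, the spectrum of $y$ "on $Z$" means that of $1_Zy$.

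**Following that branch.** Fix $i$ and call $(\pi,i)$ the *main branch*. Start with $y=x_i$ and the partition into cosets of $U_0^\perp$. We refine the partition by revealing answers, and we modify $y$ as we go. The order in which answers are revealed does not affect the final partition into the cells $Z^*$. On every current cell $Z$, the spectrum of $y$ will stay inside $S+V(Z)$.

The first unrevealed query of a branch is *pending*. Its linear map is fixed on each current cell. "Light" will refer to the pending query of the main branch. We use two operations.

* **Short reveal.** Reveal pending short answers of other branches, at most one per branch. Their images span at most $2Ir$ dimensions, so the lightness bound grows by a factor of at most $t$.
* **Pruned step.** Choose some pending queries, including the main one. On a cell $Z$, let $U$ be the sum of $V(Z)$ and their images. Reveal their answers. Where the main answer is $w$, apply $P_{X_w(U)}$.

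After a pruned step, the spectrum is $1$-light for $A_w$, and hence for the next main query. Suppose that before the step either the main query was long and the spectrum $t^2$-light, or it was short and the spectrum $1$-light. Then Lemma 8 shows that $y$ changes by at most $2^{-\theta r/2}\|y\|$. Its norm does not increase.

Call another branch *passed at stage $j$* if, in some position at most $j$, its label has a $0$ and the main label has a $1$. We maintain the following invariant.

> At stage $j$, passed branches have revealed all answers through $y_j$. The remaining branches, including the main one, have revealed exactly the answers preceding $y_j$. The spectrum on each cell is $t$-light.

This holds at stage $0$. To go from stage $j-1$ to stage $j$, proceed as follows.

1. Reveal the short answers in round $j$, if any, of the branches already passed. The spectrum is now $t^2$-light.
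2. Take a pruned step with the pending queries of all branches. Passed branches reveal $y_j$, and the others reveal $y_{j-1}$. The spectrum is now $1$-light.
3. If the main bit $j$ is $0$, reveal the short answers in round $j$, if any, of the branches not yet passed. The spectrum is $t$-light.
4. If the main bit $j$ is $1$, take a second pruned step with the main branch and all branches not yet passed. Those with bit $1$ reveal their short answer. Those with bit $0$ reveal $y_j$ and become passed. The spectrum is $1$-light.

In both cases the invariant holds at stage $j$.

By the choice of labels, every other branch is passed at stage $J$. So $R_{\pi'}$ is known on each cell, and $R_\pi$ is the last main answer plus a known constant. Apply Lemma 8 once more, with $U=V(Z^*)+\operatorname{im}A^{(L)}_{R_{\pi'}}$ and the sets $X_{R_\pi}(U)$. This $U$ is the same for all final cells $Z^*$ inside a current cell. The resulting function lies in the range of $\Pi$.

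We have made at most $2J+1$ projections, so $\|x_i-\Pi x_i\|\le(2J+1)2^{-\theta r/2}\|x_i\|$. Summing over $i$ gives
$$\|x-\Pi x\|\le2^{-2\lambda}+\sqrt I\,(2J+1)2^{-\theta\lambda^2/2}\le2^{1-2\lambda}.$$
This proves (3). ∎

## 6. Raising the exponent

Let $\mathcal P(\alpha)$ be the following statement.

> For every $c>0$ there are $\gamma,K>0$ such that, for all large $n$ and all integers $\log^2n\le\tau\le n^\gamma$, there are computable functions $H_1,\dots,H_{2^\tau}:\mathbb F_2^n\to[-1,1]$ satisfying:
>
> **(a)** $\mathbb EH_i^2\ge n^{-K}$;
>
> **(b)** $H_i$ has a $(2^{cn},2^{-\tau})$-envelope;
>
> **(c)** $\|P_T\,H_i^aH_{i'}^{a'}\,P_T\|_{\rm op}\le2^{-\tau}$ for all $i\ne i'$, all $a,a'$, and all $|T|\le2^{\alpha n}$.

The values will be rational, with a common denominator of $O(n)$ bits. Distinct nontrivial characters show that $\mathcal P(0)$ holds.

**Proposition 10.** *If $0\le\alpha<\alpha'\le1-\varepsilon$ and $\alpha'-\alpha\le\varepsilon^2/1000$, then $\mathcal P(\alpha)$ implies $\mathcal P(\alpha')$.*

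The proof occupies the rest of this section.

### 6.1 Construction

We may assume that $c$ is rational and $c\le\varepsilon^2/1000$. Set
$$s=\lceil8\tau/\theta\rceil,\qquad\lambda=5s,\qquad D=2^{3s},\qquad h=\lfloor\ell/40\rfloor,$$
$$L=2\lfloor cn/20\rfloor,\qquad\Delta=cn/8,\qquad W=2^{cn/100},\qquad\beta=n2^{-L/2}.$$
Note that $\beta W^2$ is exponentially small in $n$. Choose $\gamma$ small enough that $s$ is admissible and the following four ingredients are available.

1. Lemma 4 gives $g$ on $\mathbb F_2^\ell$ with a $(W,2^{-\lambda})$-envelope and $\|g''\|\le2^{-\lambda}$. For $w\in\mathbb F_2^s$, put $g_w=g\circ A_w^T$.
2. Lemma 5 with $k=h$ gives maps $C_z$, for $z\in\mathbb F_2^s$, of output length $h'\le(1+\varepsilon/16)h+s$. Put $n'=n-h'\ge n/2$. Choose injective linear maps $E_z:\mathbb F_2^{n'}\to\ker C_z$.
3. The hypothesis $\mathcal P(\alpha)$, with parameters $c/100$ and $\lambda$, gives functions on $\mathbb F_2^{n'}$. Keep $2^s$ of them, called $G_e$. They have $(W,2^{-\lambda})$-envelopes, and $\mathbb EG_e^2\ge n^{-K}$.
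4. Proposition 9 gives selectors with parameters $\lambda$ and $L$. Put $Y_\pi(\xi)=\Lambda_{\pi,Z}^T\xi$ for $\xi\in Z\in\mathcal Z_\pi$.

Refining $\mathcal Z_\pi$ by the value of $Y_\pi$ gives the *fine cells* of $\pi$. They have codimension at most $L+\sqrt n\le\Delta$, so there are at most $2^\Delta$ of them.

Identify $\mathbb F_2^L$ with $\mathbb F_{2^{L/2}}^2$. As in [AGHP], define
$$\psi(y,y')=\big(\operatorname{Tr}(y^jy')\big)_{j=1}^{n'}\in\mathbb F_2^{n'}.$$
For $u\ne0$,
$$\text{every Fourier coefficient of }\chi_u\circ\psi\text{ has modulus at most }\beta.\tag{5}$$
Indeed, averaging over $y'$ bounds the coefficient by the probability that the nonconstant polynomial $\sum_ju_jy^j$ takes a prescribed value.

Assign a different selector to each tuple
$$\pi=(i,w,z,e)\in[2^\tau]\times\mathbb F_2^s\times\mathbb F_2^s\times[2^s].$$
Let $\mathcal I_i$ be the set of $D$ tuples with first entry $i$. Define
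$$\zeta_\pi(\xi)=E_z^T\xi+\psi(Y_\pi(\xi))+b_\pi,\qquad\Gamma_\pi=G_e\circ\zeta_\pi,\qquad f_\pi=g_w\Gamma_\pi .$$
Choose $b_\pi\in\mathbb F_2^{n'}$ by exhaustive search so that $\mathbb Ef_\pi^2\ge n^{-K}$. This is possible because the average of $\mathbb Ef_\pi^2$ over $b_\pi$ is $\mathbb EG_e^2$. Finally, put
$$H_i=\frac1\rho\sum_{\pi\in\mathcal I_i}\kappa_\pi f_\pi,\qquad\rho=\lceil3\sqrt{nD}\rceil,$$
with signs $\kappa_\pi$ chosen as follows.

**The signs, and property (a).** For independent random signs, let $F=\sum_{\pi\in\mathcal I_i}\kappa_\pi f_\pi$. Khintchine's inequality gives $\mathbb E_\kappa F(\xi)^{2n}\le(2nD)^n$. Hence
$$\|F\|^2-D^2\sum_\xi(F(\xi)/\rho)^{2n}\tag{6}$$
has expectation at least $Dn^{-K}-D^22^{-n}\ge Dn^{-K}/2$.

Fix the signs one at a time without decreasing the conditional expectation of (6). The required moments of independent sums are computed by adding one summand at a time with the binomial theorem. At the end, (6) is at least $Dn^{-K}/2>0$. Since $\|F\|^2\le D^2$, this forces $|F|\le\rho$ everywhere. It also gives $\mathbb EH_i^2\ge n^{-K-2}$.

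**Property (b).** We have $f_\pi=(g\otimes G_e)\circ\Psi$, where $\Psi(\xi)=(A_w^T\xi,\zeta_\pi(\xi))$. Consider $\chi_{(u_1,u_2)}\circ\Psi$. On each fine cell it is a character up to sign, so its $A$-norm is at most $2^\Delta$.

If $u_2=0$ and $u_1\ne0$, its mean is zero. If $u_2\neq0$, then by (5) it agrees on each $Z\in\mathcal Z_\pi$ with a sum
$$\sum_vc_v\,\chi_{u_0+\Lambda_{\pi,Z}v},\qquad|c_v|\le\beta .$$
Since $\Lambda_{\pi,Z}$ is injective modulo $V(Z)$, at most one term has nonzero mean on $Z$. So the mean has modulus at most $\beta$.

By Lemma 3(2) and 3(3), $f_\pi$ has an $(8W^22^\Delta,\,4\cdot2^{-\lambda})$-envelope. Adding $D$ such envelopes proves (b).

### 6.2 Spreading

Fix $T$ with $|T|\le2^{\alpha'n}$.

**Lemma 11.** *There is $\eta=O(2^{-\theta s/2})$ such that, for every $i$, every shift $a$ and every function $v$,*
$$\sum_{\pi\in\mathcal I_i}\|P_T(f_\pi^a v)\|^2\le\eta D\|v\|^2 .$$

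*Proof.* By translating and scaling $v$, we may assume $a=0$ and $\|v\|=1$.

**Step 1: $g_w$ creates some spread.** We first show that for $|R|\le2^{\ell/20}$,
$$\mathbb E_w\|P_R(g_wv)\|^2=O(2^{-\theta s/2}).\tag{7}$$
By duality, it suffices to prove
$$\sum_{w,w'}\langle g_wy_w,g_{w'}y_{w'}\rangle=O(2^{s-\theta s/2})\tag{8}$$
whenever the $y_w$ have spectrum in $R$ and $\sum_w\|y_w\|^2=1$.

Take sets $R_w$ from Lemma 6 with $U=0$, and put $y_{w,w'}=P_{R_{w'}}y_w$. Then
$$\sum_{w,w'}\|y_w-y_{w,w'}\|^2\le2^{s-\theta s}.$$
By Cauchy–Schwarz, at a total cost of $O(2^{s-\theta s/2})$ we may replace the terms of (8) by
$$\langle g_wy_{w,w'},\,g_{w'}y_{w',w}\rangle=\langle g_{w'}y_{w,w'},\,g_wy_{w',w}\rangle .$$

For each $w$, the images of $A_w$ and $A_{w'}$ meet nontrivially for at most a $2^{-\theta s}$ fraction of the $w'$. This follows from Lemma 6 with $X=U=\operatorname{im}A_w$. Such pairs contribute at most $2^{s-\theta s}$ in total.

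Consider any other pair. Since $R_{w'}$ is $1$-light for $A_{w'}$, every function $\phi$ on $\mathbb F_2^\ell$ satisfies
$$\|(\phi\circ A_{w'}^T)\,y_{w,w'}\|=\|\phi\|\,\|y_{w,w'}\|.$$
So we may replace $g$ by $g'$ in both factors, at a cost of $O(2^{-\lambda})\|y_w\|\|y_{w'}\|$. The images meet trivially, so all Fourier coefficients of $(g'\circ A_w^T)(g'\circ A_{w'}^T)$ have modulus at most $2^{-\ell/10}$. The remaining term is therefore at most $|R|2^{-\ell/10}\|y_w\|\|y_{w'}\|$. Summing proves (8), and hence (7).

Now let $R$ be the union, over $w$, of the positions of the $2^h$ Fourier coefficients of $g_wv$ of largest modulus. Then $|R|\le2^{h+s}\le2^{\ell/20}$. The functions
$$v_w=g_wv-P_R(g_wv)$$
satisfy $\|v_w\|\le1$ and $\widehat{v_w}(u)^2\le2^{-h}$ for all $u$.

**Step 2: crowded cosets receive little mass.** Call a coset of $\operatorname{im}E_z$ *crowded* if it contains more than $2^{\alpha n'-2\Delta}$ points of $T$. Let $T_z^+$ be the part of $T$ in crowded cosets, and let $T_z^-=T\setminus T_z^+$.

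Let $\Omega$ be the union of the spaces $V(Z)$ over all fine cells of all selectors. Then $|\Omega|\le2^{\lambda+2\Delta}$, and $\Gamma_\pi$ has spectrum in $\Omega+\operatorname{im}E_z$. Put $X_z=T_z^++\Omega+\operatorname{im}E_z$. Since $|\Gamma_\pi|\le1$,
$$\|P_{T_z^+}(\Gamma_\pi v_w)\|\le\|P_{X_z}v_w\|.$$
The set $X_z$ is a union of at most $2^{\alpha'n-\alpha n'+4\Delta+\lambda}$ cosets of $\operatorname{im}E_z$. Since $h=\varepsilon n/320+O(1)$, the exponent is at most
$$\frac{\varepsilon^2n}{1000}+(1-\varepsilon)\Big(1+\frac\varepsilon{16}\Big)h+\frac{\varepsilon^2n}{2000}+o(n)\le h-\frac{\varepsilon^2n}{1000}.$$

The vector $\widehat{v_w}^{\,2}$ is a convex combination of vectors $2^{-h}1_X$ with $|X|\le2^h$. Points of such an $X$ that have no collision under $C_z$ lie in distinct cosets of $\operatorname{im}E_z$. Lemma 5 therefore gives
$$\mathbb E_z\|P_{X_z}v_w\|^2\le2^{-\theta s}+2^{-\varepsilon^2n/1000}.\tag{9}$$

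**Step 3: induction on the other cosets.** Fix $i,w,z$, and let $\pi,\pi'$ have last entries $e\ne e'$. Let $Z$ be an intersection of a fine cell of $\pi$ with a fine cell of $\pi'$. On $Z$, the product $\Gamma_\pi\Gamma_{\pi'}$ agrees with
$$\Theta_Z=(G_e^bG_{e'}^{b'})\circ E_z^T$$
for some shifts $b,b'$. Multiplication by $\Theta_Z$ preserves each frequency coset of $\operatorname{im}E_z$. On each such coset it acts as multiplication by $G_e^bG_{e'}^{b'}$ on $\mathbb F_2^{n'}$.

If $y,y'$ have spectrum in $T_z^-$, then $1_Zy$ and $1_Zy'$ have spectrum in $T_z^-+V(Z)$. As $|V(Z)|\le2^{2\Delta}$, this set has at most $2^{\alpha n'}$ points in each coset. Property (c) for the $G_e$ gives
$$|\langle1_Zy,\Theta_Z1_Zy'\rangle|\le2^{-\lambda}\|1_Zy\|\|1_Zy'\|.$$
Summing over $Z$ gives $|\langle\Gamma_\pi y,\Gamma_{\pi'}y'\rangle|\le2^{-\lambda}\|y\|\|y'\|$. Thus, for any $y_e$ with spectrum in $T_z^-$,
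$$\Big\|\sum_e\Gamma_{(i,w,z,e)}y_e\Big\|^2\le(1+2^{s-\lambda})\sum_e\|y_e\|^2.$$
By duality,
$$\mathbb E_e\|P_{T_z^-}(\Gamma_\pi v_w)\|^2\le2^{1-s}.\tag{10}$$

Finally,
$$P_T(f_\pi v)=P_T\big(\Gamma_\pi P_R(g_wv)\big)+P_{T_z^+}(\Gamma_\pi v_w)+P_{T_z^-}(\Gamma_\pi v_w).$$
The mean squares of these three terms are bounded by (7), (9) and (10). ∎

### 6.3 Cancellation

Let $T_\pi$ be the subsets of $T$ given by Proposition 9.

**Lemma 12.** *If $\pi\ne\pi'$ and $x$ has spectrum in $T_\pi\cap T_{\pi'}$, then for all $a,a'$,*
$$|\langle x,f_\pi^af_{\pi'}^{a'}x\rangle|=O(2^{-\lambda})\|x\|^2 .$$

*Proof.* Write $\pi=(i,w,z,e)$ and $\pi'=(i',w',z',e')$. Apply Proposition 9 with $V_0=\operatorname{im}A_w+\operatorname{im}A_{w'}$. Since $|f_\pi|,|f_{\pi'}|\le1$, replacing $x$ by $\tilde x$ costs at most $2^{1-\lambda}\|x\|^2$.

Fix a cell $Z^*$ for which $y=1_{Z^*}\tilde x$ is nonzero. The factors $g_w^a$ and $g_{w'}^{a'}$ are constant signs on $Z^*$. Draw $\xi$ with probability proportional to $y(\xi)^2$. We claim that
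$$\big(\zeta_\pi(\xi+a),\ \zeta_{\pi'}(\xi+a')\big)$$
is $\beta$-biased. By (5), a nontrivial character of this pair agrees on $Z^*$ with a sum
$$\sum_{v,v'}c_{v,v'}\,\chi_{u_0+\Lambda_{\pi,Z}v+\Lambda_{\pi',Z'}v'}(\xi),\qquad|c_{v,v'}|\le\beta .$$
The spectrum of $y$ is jointly $1$-light, so (2) proves the claim.

Lemma 3(1), applied to $G_e\otimes G_{e'}$, now gives
$$|\langle y,f_\pi^af_{\pi'}^{a'}y\rangle|\le(3\cdot2^{-\lambda}+8\beta W^2)\|y\|^2.$$
Sum over $Z^*$. ∎

### 6.4 Property (c)

Fix $i\ne i'$, shifts $a,a'$, and a unit vector $x$ with spectrum in $T$. Below, $\pi$ ranges over $\mathcal I_i$ and $\pi'$ over $\mathcal I_{i'}$. Put
$$\phi_\pi=\kappa_\pi f_\pi^a,\qquad\phi_{\pi'}=\kappa_{\pi'}f_{\pi'}^{a'},\qquad Q_\pi=P_{T\setminus T_\pi},\qquad Q_{\pi'}=P_{T\setminus T_{\pi'}}.$$
These projections commute. For either index set and any $y$,
$$\sum_\pi\|Q_\pi y\|^2\le n\|y\|^2,\qquad\sum_\pi\|Q_\pi y\|\le\rho\|y\|,\qquad\Big\|\sum_\pi\phi_\pi\Big\|_\infty\le\rho .\tag{11}$$

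By Lemma 12,
$$\sum_{\pi,\pi'}\big\langle(1-Q_\pi)(1-Q_{\pi'})x,\ \phi_\pi\phi_{\pi'}(1-Q_\pi)(1-Q_{\pi'})x\big\rangle=O(D^22^{-\lambda}).$$
Expand the left side into sixteen sums. The one with no $Q$ equals $\rho^2\langle x,H_i^aH_{i'}^{a'}x\rangle$. Up to exchanging the two sides or the two index sets, each of the other fifteen has one of three forms.

* **$Q_\pi$ occurs on both sides.** For fixed $\pi$, the sum over $\pi'$ has modulus at most $\rho\|Q_\pi x\|^2$. This follows from the third bound in (11) if $Q_{\pi'}$ is absent, and from the second otherwise. The total is at most $\rho n$.

* **$Q_\pi$ occurs only on the left, and $Q_{\pi'}$ does not occur on the left.** The sum is $\sum_\pi\langle Q_\pi x,P_T(\phi_\pi v)\rangle$, where $v$ is $\sum_{\pi'}\phi_{\pi'}x$ or $\sum_{\pi'}\phi_{\pi'}Q_{\pi'}x$. In both cases $\|v\|\le\rho$. Cauchy–Schwarz and Lemma 11 give the bound $\sqrt{n\eta D}\,\rho\le\sqrt\eta\,\rho^2$.

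* **Both projections occur only on the left.** We have $\sum_{\pi,\pi'}\|Q_\pi Q_{\pi'}x\|^2\le n^2$. Lemma 11 gives $\sum_{\pi,\pi'}\|P_T(\phi_\pi\phi_{\pi'}x)\|^2\le\eta D^2$. So the sum has modulus at most $\sqrt\eta\,nD\le\sqrt\eta\,\rho^2$.

Dividing by $\rho^2$, we obtain
$$|\langle x,H_i^aH_{i'}^{a'}x\rangle|=O\big(D2^{-\lambda}+n/\rho+\sqrt\eta\big)=O(2^{-2\tau}).$$
This is at most $2^{-\tau}$ for large $n$. The operator in (c) is symmetric, so (c) follows.

The construction uses the inner family once, and all its other steps take time $2^{O(n)}$. This proves Proposition 10. ∎

## 7. Proof of Theorem 1 and Corollary 2

Starting from $\mathcal P(0)$, at most $\lceil1000/\varepsilon^2\rceil$ applications of Proposition 10 give $\mathcal P(1-\varepsilon)$. Running times add, so the exponent in the running time stays absolute. Let $\gamma_1\in(0,1)$ and $K$ be the constants for $c=1$. Given a large $N$, put
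$$\tau=4\lfloor(\log N)^{\gamma_1/2}\rfloor,\qquad n=\lceil\log N\rceil-\tau/2,\qquad b=2^{\tau/2},\qquad d=2^{\tau/4}.$$
Take $H_1,\dots,H_b$ from $\mathcal P(1-\varepsilon)$, and let $\mu_i=\mathbb EH_i^2\ge n^{-K}$.

**Equalizing the squares.** We choose shifts $a_1,\dots,a_d$ such that
$$\Big|\frac1d\sum_{l=1}^dH_i(\xi+a_l)^2-\mu_i\Big|\le6\sqrt{n/d}\qquad\text{for all }i,\xi.\tag{12}$$
For independent uniform shifts, symmetrization and Khintchine's inequality bound the $2n$-th moment of each left side by $(8n/d)^n$. There are at most $4^n$ pairs $(i,\xi)$, so these moments sum to at most $(32n/d)^n$. Fixing the shifts one at a time by conditional expectations gives (12).

**The matrix.** Index rows by $(l,\xi)\in[d]\times\mathbb F_2^n$ and columns by $(i,u)\in[b]\times\mathbb F_2^n$. Set
$$\Phi_{(l,\xi),(i,u)}=\frac{H_i(\xi+a_l)\,\chi_u(\xi)}{\sqrt{d\,2^n\mu_i}} .$$
View a vector $x$ as the list of Fourier coefficients of functions $x_1,\dots,x_b$. Then
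$$\|\Phi x\|_2^2=\sum_{i,i'}\frac1{d\sqrt{\mu_i\mu_{i'}}}\sum_{l=1}^d\langle x_i,H_i^{a_l}H_{i'}^{a_l}x_{i'}\rangle .$$
If $x$ has at most $2^{(1-\varepsilon)n}$ nonzero entries, all the spectra lie in one set of at most that size. Apply (12) to the terms with $i=i'$, and property (c) to the others. This gives
$$\big|\|\Phi x\|_2^2-\|x\|_2^2\big|\le n^K\big(6\sqrt{n/d}+b2^{-\tau}\big)\|x\|_2^2\le2^{-\tau/10}\|x\|_2^2 .$$
The matrix has $b2^n\ge N$ columns and $d2^n\le2N2^{-\tau/4}$ rows. Also $2^{(1-\varepsilon)n}\ge N^{1-2\varepsilon}$. Take $\gamma=\gamma_1/3$. Delete surplus columns and add zero rows to reach the size $m\times N$.

**Rationality and full spark.** Approximate each entry within $N^{-3}$ by an integer multiple of $N^{-3}$, obtaining $\Phi_0$. Let $V=(j^{\,i-1})_{i\le m,\,j\le N}$, a full spark Vandermonde matrix.

For any set $J$ of $m$ columns, $\det\big(N^3(\Phi_0)_J+tV_J\big)$ is an integer polynomial in $t$ with leading coefficient $\det V_J\ne0$. Its coefficients have modulus at most $2^{N^3}$. Its nonzero roots therefore have modulus at least $(1+2^{N^3})^{-1}$, so $t=2^{-N^4}$ is not a root.

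For this $t$, the matrix $\Phi_0+N^{-3}tV$ is rational and full spark. It differs from $\Phi$ by $O(N^{-2})$ in operator norm. Its restricted isometry constant of order $\lfloor N^{1-2\varepsilon}\rfloor$ is therefore at most $2^{-(\log N)^\gamma}$. Replacing $\varepsilon$ by $\varepsilon/2$ proves Theorem 1. ∎

For Corollary 2, note that the construction is uniform in rational $\varepsilon$, and that $\gamma$ and $N_0$ are effective. Let $\varepsilon=\varepsilon(N)$ tend to zero slowly enough that $N\ge N_0(\varepsilon)$ and $(\log N)^{\gamma(\varepsilon)}\to\infty$. Take the least $m$ allowed by Theorem 1. The running time stays polynomial because $C$ is absolute. ∎
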